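\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3.5cm,bottom=3.5cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vg}{\mathbf{g}}
\newcommand{\vxi}{\boldsymbol{\xi}}
\newcommand{\veta}{\boldsymbol{\eta}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\D}{{\rm d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathbb{M}}
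\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}


\begin{document}

\title[Interpenetration in the vanishing viscosity limit]{Interpenetration of compressible fluid flows in the vanishing viscosity limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the vanishing viscosity limit for the unforced isentropic Navier--Stokes system in the plane. We show that two streams of gas in supersonic relative motion can pass through each other in this limit, with no shock and no loss of energy. More precisely, every smooth periodic supersonic solution of the two--stream system is a weak limit of smooth solutions of the Navier--Stokes system, and also of the Euler system. Consequently, even for strongly convergent initial data,
\begin{itemize}
\item the limit may fail to solve the Euler system although the limit datum is of class $C^\infty$ (here $\gamma=2$ and vacuum is allowed);
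\item the same failure occurs for all Riemann data with a large compressive jump (here $\gamma>1$ and there is no vacuum);
\item viscosity does not select a unique limit, and the statistical limit need not be equivalent to any solution of the Euler system driven by It\^o noise.
\end{itemize}
The main tool is a hydrostatic limit which requires neither analyticity nor stability of the shear at short wavelengths.
\end{abstract}

\maketitle

\section{Introduction}

The compressible Euler system in several space dimensions has too many admissible weak solutions. Chiodaroli, De Lellis, and Kreml \cite{CDK} found infinitely many for Riemann data, and Chiodaroli et al. \cite{CKMS} for certain $C^\infty$ data with the pressure $\vr^2$. A common hope is that the physical solution is singled out by the vanishing viscosity limit.

Feireisl and Hofmanov\'a \cite{FH} examined this limit from a statistical point of view and arrived at two scenarios. Either the limit is a statistical solution of the Euler system, or it is oscillatory and carries a non--zero Reynolds defect. Their analysis does not decide whether the second scenario is ever produced by the dynamics. Oscillations can of course be inserted in the initial data, as in the examples of DiPerna and Majda \cite{DM}. The question is whether they arise from strongly convergent data and, above all, whether they arise after the breakdown of a smooth solution.

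In one space dimension they do not, by the theorem of Chen and Perepelitsa \cite{CP}. In addition, shocks are unique and stable among one--dimensional inviscid limits, see Kang and Vasseur \cite{KV} and Mei and Yuan \cite{MY}. In several dimensions, Gu\`es et al. \cite{GMWZ} constructed viscous approximations of spectrally stable shocks. Recently, Chen, Cheng, Vasseur, and Wang \cite{CCVW} proved that weak planar shocks are selected in two dimensions, for a density--dependent viscosity, if the distance of the data from planar ones is exponentially small in a negative power of the viscosity. On the other hand, the computations of Elling \cite{El} suggest that an arbitrarily thin filament can destroy a planar shock. We prove that thin filaments can indeed change the inviscid limit at leading order, even for smooth limit data, and we identify the resulting flow.

We consider the Navier--Stokes system in $\R^2$,
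\begin{equation}\label{NS}
\partial_t\vr+\Div(\vr\vu)=0,\qquad
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p(\vr)=\ep\Div\mathbb{S}(\nabla\vu),
\end{equation}
\[
\mathbb{S}(\nabla\vu)=\mu(\nabla\vu+\nabla^t\vu-\Div\vu\,\mathbb{I})+\mu_b\Div\vu\,\mathbb{I},\qquad p(\vr)=a\vr^\gamma,
\]
with constants $\mu>0$, $\mu_b\ge0$, $a>0$, $\gamma>1$. The Euler system corresponds to $\ep=0$. We write $c=\sqrt{p'(\vr)}$ for the speed of sound and $h=c^2/(\gamma-1)$ for the enthalpy.

\begin{Definition}[Two--stream flow]\label{Dts}
A \emph{two--stream flow} is a solution, depending on $t$ and $x=x_1$, of
\begin{equation}\label{TS}
\partial_t\vr_j+\partial_x(\vr_ju_j)=0,\qquad
\partial_tu_j+u_j\partial_xu_j+\partial_xh(\vr)=0,\qquad j=1,2,\qquad \vr=\vr_1+\vr_2 .
\end{equation}
It is \emph{supersonic} if $u_2-u_1>2c(\vr)$.
\end{Definition}

The total momentum $m=\vr_1u_1+\vr_2u_2$ of such a flow satisfies
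\begin{equation}\label{Rey}
\partial_t\vr+\partial_xm=0,\qquad
\partial_tm+\partial_x\Big(\frac{m^2}{\vr}+p(\vr)\Big)=-\partial_x\mathfrak{R},\qquad
\mathfrak{R}=\frac{\vr_1\vr_2}{\vr}(u_2-u_1)^2 .
\end{equation}
The Reynolds defect $\mathfrak{R}$ vanishes as long as the streams occupy disjoint sets, and becomes positive when they overlap. Our main results are the following.
\begin{enumerate}
\item Every smooth periodic supersonic two--stream flow with $\vr_j>0$ is a weak limit of smooth, uniformly bounded solutions of \eqref{NS} as $\ep\to0$. It is also a weak limit of smooth solutions of the Euler system (Theorem \ref{Tts}).
\item Let $\gamma=2$. Two smooth gas clouds, initially disjoint and thrown at each other fast enough, can cross each other in the inviscid limit and separate again. The data converge in the energy norm to a $C^\infty$ datum, and the limit does not solve the Euler system (Theorem \ref{Tcl}).
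\item Let $\gamma>1$. All Riemann data with $u_L-u_R\ge M_\gamma\max\{c_L,c_R\}$ admit a continuous self--similar inviscid limit with $\partial_x\mathfrak{R}\not\equiv0$ (Theorem \ref{Tri}).
\item There are smooth data, as well as single shocks, with two different inviscid limits. The associated statistical limits cannot be modeled by stochastic forcing of It\^o type (Corollary \ref{Cst}).
\end{enumerate}
The same results hold in three dimensions, since one may add a variable on which nothing depends.

We arrange the streams in alternating layers of thickness $\delta$ parallel to the $x_1$--axis. For $\delta\to0$ the motion is formally hydrostatic, as in the long wave theory of Benney \cite{Be}, Zakharov \cite{Za}, and Teshukov \cite{Te}. The classical proofs of the hydrostatic limit, by Grenier \cite{Gr} and Brenier \cite{Br} in the incompressible case, rest on stability of the shear. This is not to be expected here, since smooth shear layers are known to be unstable at every Mach number \cite{BDB,WWWZ}. An error of size $\delta^N$ may then be amplified by a factor $e^{C/\delta}$.

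The way out is that the initial data are at our disposal. We therefore need only \emph{solvability} of the linearized problem with a polynomial bound. By duality, the obstructions are near--solutions of the adjoint problem that are small at both ends of the time interval. They are near--null vectors of a symmetric form, the second variation of the action. We prove that this form is strictly increasing in $\delta^2$ on all such vectors. A count of dimensions then shows that obstructions cannot exist for every $\delta$. The idea of avoiding resonances through monotonicity in a parameter goes back to Wegner \cite{We}, and was used in elliptic singular perturbation problems by Malchiodi and Montenegro \cite{MM}.

Section \ref{S2} introduces hydrostatic flows. Section \ref{S3} treats the linearized problem and contains the main argument. In Section \ref{S4} we deduce the hydrostatic limit, and in Section \ref{S5} we apply it to two--stream flows. Section \ref{S6} deals with strongly convergent data. The limitations of the results are listed in Section \ref{S7}.

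\section{Euler system in thin layers}\label{S2}

Put $x=x_1$, $y=x_2/\delta$, $s=\delta^2$, and write the physical velocity as $(u,\delta v)$. Until Theorem \ref{Tts}, we denote $\vu=(u,v)$, $\nabla=(\partial_x,\partial_y)$, and $D_t=\partial_t+\vu\cdot\nabla$. The Euler system becomes
\begin{equation}\label{Es}
\partial_t\vr+\Div(\vr\vu)=0,\qquad \G D_t\vu+\nabla h(\vr)=0,\qquad \G={\rm diag}(1,s).
\end{equation}
We work on $[0,T]\times\T^2$, where the period in $x$ is fixed and the period in $y$ is $2$. A pair consisting of a scalar and a vector field is \emph{symmetric} if the scalar and the first component are even in $y$, and the second component is odd. The linearization of \eqref{Es} is
\[
\LL_s(r,\vw)=\Big(\partial_tr+\Div(r\vu+\vr\vw),\ \G(D_t\vw+\vw\cdot\nabla\vu)+\nabla(h'(\vr)r)\Big).
\]

\begin{Definition}[Regular hydrostatic flow]\label{Dh}
A \emph{hydrostatic flow} is a smooth symmetric solution $(\vr^0,\vu^0)$ of \eqref{Es} with $s=0$ and $\vr^0>0$. It is \emph{regular} if $\LL_0(r,\vw)=F$ has a smooth symmetric solution on $[0,T]\times\T^2$ for every smooth symmetric $F$.
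\end{Definition}

\subsection{Approximate solutions}
Fix a regular hydrostatic flow. The higher terms of a formal solution of \eqref{Es} in powers of $s$ solve equations of the form $\LL_0(r,\vw)=F$, and therefore exist. Borel's lemma yields a symmetric family $(\vr^s,\vu^s)$, smooth in $(s,t,x,y)$ for $0\le s\le s_0$, which solves \eqref{Es} up to errors $O(s^\infty)$ in every $C^k$. We replace $\vr^s$ by the solution of the equation of continuity with velocity $\vu^s$ and the same initial value. This changes $\vr^s$ by $O(s^\infty)$. Thus the equation of continuity holds exactly, and
\begin{equation}\label{res}
\vg:=\G D_t\vu^s+\nabla h(\vr^s)=O(s^\infty).
\end{equation}
In Sections \ref{S2}--\ref{S4} all coefficients are evaluated on this family, and we often omit the superscript $s$. Note that $\partial_y\vr=O(s)$.

\subsection{Symmetric form}
Following \cite{MUK}, we use $U=(U_0,U_1,U_2)=(2c/(\gamma-1),u,\delta v)$. Then \eqref{Es} reads $\partial_tU+\A(U)U=0$, where
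\[
\A(U)=U_1\partial_x+\delta^{-1}U_2\partial_y+\tfrac{\gamma-1}{2}U_0\big(A_1\partial_x+\delta^{-1}A_2\partial_y\big),\qquad A_i=e_0\otimes e_i+e_i\otimes e_0 .
\]
The linearization at $U^s$ is
\begin{equation}\label{L}
L=\partial_t+\A(U^s)+B,\qquad B=\delta^{-1}u_y\,e_1\otimes e_2+O(1).
\end{equation}
Here and below $O(1)$ means bounded independently of $\delta$. The operator $\A(U^s)+\A(U^s)^*$ is multiplication by a matrix of size $O(1)$. Finally, if $\LL_s(r,\vw)=(F_0,F_1,F_2)$, then
\begin{equation}\label{conv}
W=(cr/\vr,\,w_1,\,\delta w_2)\quad\mbox{satisfies}\quad LW=(cF_0/\vr,\,F_1,\,F_2/\delta).
\end{equation}

\section{Linearized problem}\label{S3}

We write $\|\cdot\|_m$ for the norm of $H^m(\T^2)$ and $\|\cdot\|$ for the norm of $L^2((0,T)\times\T^2)$. Throughout, $\delta$ is small and $C$ is independent of $\delta$.

\subsection{High frequencies}
The first lemma says that exponential growth in $1/\delta$ can only come from frequencies below a power of $1/\delta$. Let $J=\chi(D/j)$, $j\ge1$, be a mollifier, with a fixed radial $\chi\in C_c^\infty(\R^2)$ equal to $1$ near the origin.

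\begin{Lemma}[High frequency estimate]\label{Lhf}
For $m\in\{3,6\}$ and $t_0\in[0,T]$,
\begin{equation}\label{hf}
\sup_t\|W\|_m\le\delta^{-C}\Big(\|W(t_0)\|_m+\|LW\|_{L^2H^m}+\|W\|_{L^2H^{-6}}\Big),
\end{equation}
and the same holds for the adjoint $L^*$. If $m=3$ and $LW=F+J\A(V)JW$, then $\|LW\|_{L^2H^3}$ in \eqref{hf} may be replaced by $\|F\|_{L^2H^3}+\sup_t\|V\|_3^{1/2}\sup_t\|W\|_3$, uniformly in $j$.
\end{Lemma}

\begin{proof}
All pseudodifferential operators in this proof act on $\T^2$ and have seminorms $O(\delta^{-C})$. Only principal symbols need sharper bounds. For a frequency $k\ne0$ put $\varkappa=|(k_1,k_2/\delta)|$ and $n=(k_1,k_2/\delta)/\varkappa$. The symbol of $-i\A(U^s)$ has the simple eigenvalues and orthonormal eigenvectors
\[
\lambda_l=\vu\cdot k+lc\varkappa\quad(l=0,\pm1),\qquad
\mathbf{p}_0=(0,-n_2,n_1),\qquad \mathbf{p}_{\pm1}=(1,\pm n)/\sqrt2 .
\]
The eigenvectors depend only on $k$. Let $H_l=\partial_t+\nabla_k\lambda_l\cdot\nabla-\nabla\lambda_l\cdot\nabla_k$. As $|k_2|\le\delta\varkappa$ and $c_y=O(s)$, we have
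\[
H_lk_1=O(\varkappa),\qquad H_l\lambda_l=\partial_t\lambda_l=O(\varkappa),\qquad H_l\log\varkappa=-\delta^{-1}u_yn_1n_2+O(1).
\]
Comparison with \eqref{L} gives
\[
\mathbf{p}_l\cdot B\mathbf{p}_l=\nu_lH_l\log\varkappa+O(1),\qquad \nu_0=1,\quad\nu_{\pm1}=-\tfrac12 .
\]
Set $\omega_0=|k|$ and $\omega_{\pm1}=(k_1^2+\lambda_{\pm1}^2)^{1/2}$. The latter is comparable to $\varkappa$, uniformly in $\delta$. Hence $H_l\log\omega_l=O(1)$ for all $l$. The elliptic symbols $\vartheta_l=\varkappa^{\nu_l}\omega_l^{m-\nu_l}$ of degree $m$ therefore satisfy
\begin{equation}\label{wt}
H_l\log\vartheta_l-\mathbf{p}_l\cdot B\mathbf{p}_l=O(1).
\end{equation}

Let $\mathcal{O}$ be the unitary Fourier multiplier with columns $\mathbf{p}_l$. The off--diagonal entries of $\mathcal{O}^*L\mathcal{O}$ have order zero. Its diagonal entries are $\partial_t+S_l+b_l$, where $S_l$ is skew--adjoint with principal symbol $i\lambda_l$, and $b_l$ has principal symbol $\mathbf{p}_l\cdot B\mathbf{p}_l+O(1)$. As usual, we remove the off--diagonal entries modulo order $-1$ by a factor $I+\mathcal{K}$. The symbol of $\mathcal{K}$ has order $-1$ and is obtained by dividing these entries by $i(\lambda_l-\lambda_{l'})$. Put $\mathcal{G}={\rm diag}(\Op\vartheta_l)(I+\mathcal{K})\mathcal{O}^*$. By \eqref{wt},
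\[
\big(\partial_t+{\rm diag}(S_l)+\mathcal{E}\big)\mathcal{G}=\mathcal{G}L\quad\mbox{modulo order }m-1,
\]
where $\mathcal{E}$ has order zero and principal symbol $O(1)$. G\aa rding's inequality yields
\begin{equation}\label{en}
\Big|\frac{\D}{\D t}\|\mathcal{G}W\|_0^2-2{\rm Re}\langle\mathcal{G}LW,\mathcal{G}W\rangle\Big|\le C\|\mathcal{G}W\|_0^2+\delta^{-C}\|W\|_{m-1/2}^2 .
\end{equation}
By ellipticity, $\|W\|_m\le\delta^{-C}(\|\mathcal{G}W\|_0+\|W\|_{m-1})$. The usual energy identity gives
\[
\Big|\frac{\D}{\D t}\|W\|_{m-1}^2\Big|\le\delta^{-C}\big(\|W\|_{m-1}^2+\|LW\|_{m-1}\|W\|_{m-1}\big).
\]
We apply Gronwall's lemma to \eqref{en} only, and simply integrate the last inequality. Interpolating $H^{m-1/2}$ between $H^m$ and $H^{-6}$, we obtain \eqref{hf}. For $-L^*$, the matrix $B$ is replaced by $-B^t+O(1)$, and it suffices to change the sign of $\nu_l$.

For the last claim we need
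\[
|{\rm Re}\langle\mathcal{G}J\A(V)JW,\mathcal{G}W\rangle|\le\delta^{-C}\|V\|_3\|W\|_3^2 .
\]
Let $\Lambda=(1-\Delta)^{1/2}$, $Y=\Lambda^3W$, and $\Sigma=\Lambda^{-3}\mathcal{G}^*\mathcal{G}\Lambda^{-3}$. The commutator $[\Lambda^3,\A(V)]$ maps $H^3$ to $L^2$ with norm at most $\delta^{-C}\|V\|_3$, and $[\Sigma,J]$ has order $-1$ uniformly in $j$. It remains to bound ${\rm Re}\langle\Sigma\A(V)JY,JY\rangle$, that is, the norm of $[\Sigma,\A(V)]$ on $L^2$. Now $\A(V)=\sum V_iM_i(D)$, and the symbols $M_i(k)$ commute with the principal symbol of $\Sigma$, because all of them are diagonal in the basis $(\mathbf{p}_l)$. Thus $[\Sigma,M_i(D)]$ has order zero. The norm of $[\Sigma,V_i]M_i(D)$ on $L^2$ is at most $\delta^{-C}\|V\|_{C^1}$ by the Calder\'on--Coifman--Meyer estimate. See \cite[Section 3.6]{Tay} for both commutator bounds.
\end{proof}

\subsection{Second variation of the action}
Let $(\psi,\vxi)$ be smooth and symmetric, and let it vanish at $t=T$. We regard $\vxi$ as a displacement of the particles, cf. \cite{FR}, and set
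\[
r=-\Div(\vr\vxi),\qquad \vw=D_t\vxi-\vxi\cdot\nabla\vu .
\]
Integration by parts gives, for any smooth $(\tilde r,\tilde\vw)$,
\begin{equation}\label{adj}
\iint\LL_s(\tilde r,\tilde\vw)\cdot(\psi,\vr\vxi)=\iint\big(f_0\tilde r+\vr\vf\cdot\tilde\vw\big)-\int\big(\psi\tilde r+\vr\vxi\cdot\G\tilde\vw\big)\Big|_{t=0},
\end{equation}
where
\begin{equation}\label{ff}
f_0=h'r-D_t\psi,\qquad \vf=-\nabla\psi-\G D_t\vxi+\textstyle\sum_i(\G\vxi)_i\nabla u_i,\qquad (u_1,u_2)=(u,v).
\end{equation}
By \eqref{conv}, the function $\varphi=(\vr\psi/c,\,\vr\xi_1,\,\delta\vr\xi_2)$ satisfies
\begin{equation}\label{conv2}
L^*\varphi=(\vr f_0/c,\ \vr f_1,\ \vr f_2/\delta).
\end{equation}

A direct computation using \eqref{res} shows that, for any displacement,
\begin{equation}\label{jac}
\LL_s(r,\vw)=(0,\ \mathcal{J}\vxi-\vxi\cdot\nabla\vg),\qquad \mathcal{J}\vxi=\G D_t^2\vxi+(\nabla^2h)\vxi+\nabla(h'r).
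\end{equation}
The operator $\mathcal{J}$ is associated with the symmetric form
\[
Q_s(\vxi,\tilde\vxi)=\iint\Big(\vr\,\G D_t\vxi\cdot D_t\tilde\vxi-\vr\,(\nabla^2h)\vxi\cdot\tilde\vxi-h'r\tilde r\Big).
\]
To compare different values of $s$ we use the flow $\Phi^s$ of $\vu^s$ and define $\veta$ by $\vxi\circ\Phi^s=(\nabla\Phi^s)\veta$. With $\vr_{\rm in}=\vr^s|_{t=0}$,
\[
\vw\circ\Phi^s=(\nabla\Phi^s)\partial_t\veta,\qquad (r/\vr)\circ\Phi^s=-\Div(\vr_{\rm in}\veta)/\vr_{\rm in}.
\]
Hence $Q_s$ is a form $Q_s(\veta,\tilde\veta)$ in the triple $(\veta,\partial_t\veta,\Div\veta)$, with coefficients smooth in $s\in[0,s_0]$. This form and its first two derivatives in $s$ are uniformly bounded with respect to
\[
\N(\veta)=\|\veta\|+\|\partial_t\veta\|+\|\Div\veta\|\approx\|\vxi\|+\|D_t\vxi\|+\|r\| .
\]
We write $Q_s'$ for the derivative in $s$ at fixed $\veta,\tilde\veta$, and put
\[
{\rm err}=\|(f_0,\vf)\|_{L^2H^1}+\|(\psi,\vxi)(0)\|_1 .
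\]

Apply \eqref{adj} to the pair $(\tilde r,\tilde\vw)$ generated by a displacement $\tilde\vxi$, and use \eqref{jac}. The boundary terms containing $D_t\tilde\vxi$ cancel. Moreover, $\int\psi\tilde r=\int\vr\tilde\vxi\cdot\nabla\psi$, and $\|\tilde\vxi(0)\|_0\le C\N(\tilde\veta)$. We obtain
\begin{equation}\label{null}
|Q_s(\veta,\tilde\veta)|\le C\big({\rm err}+O(s^\infty)\N(\veta)\big)\N(\tilde\veta).
\end{equation}

Finally, we introduce $\hat\vw=\vw+\G^{-1}\vf$, which involves no time derivatives. Indeed, by \eqref{ff},
\begin{equation}\label{web}
\hat w_1=-\partial_x\psi-\Omega\xi_2,\qquad s\hat w_2=-\partial_y\psi+\Omega\xi_1,\qquad \Omega=u_y-sv_x .
\end{equation}
Applying $D_t$ to the second identity in \eqref{ff}, we find
$\mathcal{J}\vxi=\nabla f_0-D_t\vf-\sum_if_i\nabla u_i+\sum_i\xi_i\nabla g_i$.
The term $D_t\vf$ cancels when $\vw$ is replaced by $\hat\vw$ in \eqref{jac}. Consequently,
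\begin{equation}\label{fw}
\|\LL_s(r,\hat\vw)\|\le Cs^{-1}{\rm err}+O(s^\infty)\N(\veta).
\end{equation}

\subsection{Monotonicity}

\begin{Lemma}[Monotonicity in the thickness]\label{Lmon}
There is $c_0>0$ such that, for all small $s>0$, the conditions $\N(\veta)=1$ and ${\rm err}\le s^2$ imply $Q'_s(\veta,\veta)\ge c_0$.
\end{Lemma}

\begin{proof}
Consider any sequence satisfying the hypotheses with $s\to0$. It suffices to bound $Q_s'(\veta,\veta)$ from below along a subsequence. We use the microlocal defect measures of G\'erard \cite{Ge} and Tartar \cite{Tar} on $(0,T)\times\T^2$, with dual variable $\zeta=(\tau,k_1,k_2)$. In limiting formulas the coefficients are those of the hydrostatic flow.

\emph{Step 1: weak limit.} Since $\psi(T)=0$, the first identity in \eqref{ff} bounds $\psi$ in $L^2$. By \eqref{adj}, any weak limit of $(\psi,\vr\vxi)$ is orthogonal to the range of $\LL_0$. By regularity of the flow, it vanishes. Thus $\vxi$, $r$, $\hat\vw$ tend to zero weakly in $L^2$, and $\|\vw-\hat\vw\|\to0$.

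Let $W=(cr/\vr,\hat w_1,\delta\hat w_2)$. Then $W(T)=0$ and $\|W_2\|\to0$, while $\|LW\|\to0$ by \eqref{conv} and \eqref{fw}. The function $BW$ is bounded in $L^2$ because $\delta^{-1}W_2=\hat w_2$. Hence
\begin{equation}\label{PW}
PW:=D_tW+c\big(A_1\partial_x+\delta^{-1}A_2\partial_y\big)W\quad\mbox{is bounded in }L^2,
\end{equation}
and the energy identity takes the form
\begin{equation}\label{en2}
\|W(t)\|_0^2\le C\int_t^T\|W\|_0^2+C\|u_yW_1\|\,\|\hat w_2\|+o(1).
\end{equation}
In particular, $W$ is bounded in $L^\infty L^2$. So is $\vxi$.

\emph{Step 2: $W\to0$ strongly.} The last equation in \eqref{PW} gives $c\,\partial_yW_0=-sD_t\hat w_2+O_{L^2}(\delta)$. From \eqref{web} we get $\partial_yW_1=s\partial_x\hat w_2-\Div(\Omega\vxi)$, and the last term is bounded in $L^2$. Therefore $\partial_yW\to0$ in $H^{-1}_{\rm loc}$, and the defect measure of $W$ is carried by $\{k_2=0\}$. Equivalently, any operator of order zero, localized in time, whose principal symbol vanishes on $\{k_2=0\}$ maps $W$ to a strongly null sequence.

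Let $\chi\in C_c^\infty(0,T)$. Let $\mathcal{X}$ be a scalar self--adjoint operator, localized in time, with principal symbol $\mathfrak{a}=\chi^2u^0_y\,k_1k_2/|\zeta|^2$. In the identity
\[
2{\rm Re}\langle PW,\mathcal{X}W\rangle=\langle[\mathcal{X},P]W,W\rangle+\langle(P+P^*)\mathcal{X}W,W\rangle
\]
the first and the last term tend to zero. The part of $P$ containing $\delta^{-1}$ contributes
\[
\langle[\mathcal{X},c\partial_y]W_0,\hat w_2\rangle+\langle[\mathcal{X},c\partial_y]\hat w_2,W_0\rangle .
\]
This tends to zero as well, since the Poisson bracket $\{\mathfrak{a},ck_2\}$ vanishes on $\{k_2=0\}$. On that set, the rest of the commutator has the limiting symbol
\[
\partial_{k_2}\mathfrak{a}\;\partial_y\big(uk_1\mathbb{I}+ck_1A_1\big)=\chi^2u_y^2\,\frac{k_1^2}{|\zeta|^2}\,\mathbb{I}.
\]
Hence the defect measure of $u_yW$ is carried by $\{k=0\}$. The equation for $W_1$ in \eqref{PW} contains no factor $\delta^{-1}$, and it shows that the defect measure of $W_1$ does not charge $\{k=0\}$. Thus $u_yW_1\to0$ in $L^2_{\rm loc}$, and in $L^2$ by the bound in $L^\infty L^2$. Now \eqref{en2} gives $\|W\|\to0$. Returning to the equation for $W_0$, we see that the defect measure of $\hat w_2$ is carried by $\{k_2=0\}$.

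\emph{Step 3: $\xi_1\to0$ and $u_y\xi_2\to0$ strongly.} Let $\mathfrak{m}$ be the defect measure of $\xi_2$, and let $\mathfrak{p}=\tau+\vu\cdot k$. As $D_t\xi_2$ is bounded in $L^2$, the measure $\mathfrak{m}$ is carried by $\{\mathfrak{p}=0\}$. The commutator identity of Step 2, with $D_t$ in place of $P$, gives $|\int\{\mathfrak{a},\mathfrak{p}\}\,\D\mathfrak{m}|\le C\sup|\mathfrak{a}|$ for every real symbol $\mathfrak{a}$ of order zero with compact support in time. We take
\[
\mathfrak{a}=\chi^2u_y\frac{k_1}{|\zeta|}\;\epsilon\arctan\frac{k_2}{\epsilon|\zeta|}
\]
and let $\epsilon\to0$. By dominated convergence, $\int_{\{k_2=0\}}\chi^2u_y^2k_1^2|\zeta|^{-2}\,\D\mathfrak{m}=0$. Since $k\ne0$ on $\{\mathfrak{p}=0\}$, the defect measures of $u_y\xi_2$ and $\hat w_2$ are mutually singular. It follows that $u_y\xi_2\,\hat w_2\to0$ in the sense of distributions.

The function $q=u^0_y/\vr^0$ is transported by $\vu^0$. Using $D_t\vxi=\vw+\vxi\cdot\nabla\vu$ and Step 2, we see that $Y=(\xi_1,q\xi_2)$ satisfies
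\[
D_tY=(0,q\hat w_2)+O(|Y|)+o_{L^2}(1),\qquad Y(T)=0 .
\]
For each $t$ we have $\int_t^T\!\int\vr q^2\xi_2\hat w_2\to0$, as the bound on $\vxi$ in $L^\infty L^2$ allows for a sharp cut--off in time. Gronwall's lemma gives $\|Y\|\to0$. Summarizing,
\begin{equation}\label{small}
\|r\|+\|\xi_1\|+\|D_t\xi_1\|+\|u_y\xi_2\|\to0,\qquad\mbox{whence}\qquad\|\xi_2\|+\|D_t\xi_2\|\ge C^{-1}.
\end{equation}

\emph{Step 4: the derivative of $Q_s$.} We differentiate $Q_s$ in Lagrangian coordinates. At fixed $\veta$, the derivatives of $\vxi$, $D_t\vxi$, and $r$ with respect to $s$ are $O(|\vxi|)$, $O(|\vxi|+|D_t\vxi|)$, and $O(|\vxi|+|r|)$, respectively. Write $h(\vr^s)=h_0(t,x)+sh_1+O(s^2)$. By \eqref{small}, every term containing a factor $s$, $r$, $\xi_1$, or $D_t\xi_1$ tends to zero. What remains is
\[
Q'_s(\veta,\veta)=\iint\vr\Big(|D_t\xi_2|^2-\partial_y^2h_1\,|\xi_2|^2\Big)+o(1).
\]
By \eqref{res}, $\partial_yh_1=-D_tv$ at $s=0$, so that $-\partial_y^2h_1=D_tv_y+v_y^2+u_yv_x$. The last summand is negligible by \eqref{small}. Integrating the first one by parts and using $\|\vxi(0)\|_0\to0$, we get
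\[
Q'_s(\veta,\veta)=\iint\vr\,|D_t\xi_2-v_y\xi_2|^2+o(1).
\]
As $\xi_2(T)=0$, the integral is at least $C^{-1}(\|\xi_2\|+\|D_t\xi_2\|)^2$. In view of \eqref{small}, this proves the lemma.
\end{proof}

\subsection{Choice of the thickness}

\begin{Proposition}[Adjoint estimate]\label{Pkey}
There is $K$ such that for every small $s_*>0$ there is $s\in[s_*,2s_*]$ for which
\begin{equation}\label{key}
\|\varphi\|\le\delta^{-K}\Big(\|L^*\varphi\|_{L^2H^6}+\|\varphi(0)\|_{-4}\Big)
\end{equation}
holds for all smooth symmetric $\varphi$ with $\varphi(T)=0$.
\end{Proposition}

\begin{proof}
Suppose that \eqref{key} fails for every $s\in[s_*,2s_*]$, and let $\delta_*=\sqrt{s_*}$. The exponents $C$, $C_1$ below do not depend on $K$. For each $s$ choose $\varphi$ with $\|\varphi\|=1$ violating \eqref{key}. By Lemma \ref{Lhf} and the equation, $\varphi$ is $O(\delta_*^{-C})$ in $L^\infty H^6\cap H^1H^5$. By interpolation, $\|\varphi(0)\|_1\le\delta_*^{K/2-C}$.

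Let $(\psi,\vxi)$ and $\veta_s$ correspond to $\varphi$ as in \eqref{conv2}. The first identity in \eqref{ff} gives $\|\psi\|\le C(\|r\|+\|f_0\|)$. So $\N(\veta_s)\ge C^{-1}$ for $K$ large, and we may renormalize to $\N(\veta_s)=1$. With $\theta=\delta_*^{K/2-C_1}$ and $K$ large, we obtain:
\begin{itemize}
\item $|Q_s(\veta_s,\tilde\veta)|\le\theta\N(\tilde\veta)$ for all $\tilde\veta$, by \eqref{null};
\item $Q'_s(\veta_s,\veta_s)\ge c_0$, by Lemma \ref{Lmon};
\item the triple $z_s=(\veta_s,\partial_t\veta_s,\Div\veta_s)$ lies within $L^2$--distance $\theta$ of a function whose norm in $H^1(0,T;H^4)$ is at most $\delta_*^{-C_1}$, by \eqref{web}.
\end{itemize}

Let $N=\delta_*^{-C_1-1}$. Let $\Pi$ be the $L^2$--projection on the modes $\cos(\pi lt/T)$, $l\le N^4$, in time and $|k|\le N$ in space. Then
\[
n:={\rm rank}\,\Pi+1\le CN^6,\qquad \|z_s-\Pi z_s\|\le CN^{-4}\delta_*^{-C_1}+\theta .
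\]
Put $s_i=s_*(1+i/n^2)$ and $\veta_i=\veta_{s_i}$ for $i=1,\dots,n$, and let $G_{ij}=Q'_{s_*}(\veta_i,\veta_j)$. By symmetry of the form, both $Q_{s_i}(\veta_i,\veta_j)$ and $Q_{s_j}(\veta_i,\veta_j)$ are at most $\theta$ in modulus. Since $|s_i-s_*|\le s_*/n$, the mean value theorem yields
\[
G_{ii}\ge c_0-Cs_*/n,\qquad |G_{ij}|\le Cs_*/n+2\theta n^2/s_*\quad(i\ne j).
\]
We now fix $K$ so large that $\theta n^3/s_*\to0$ as $s_*\to0$. Then $G\ge\frac12c_0\mathbb{I}$ for small $s_*$.

There is a unit vector $\alpha\in\R^n$ with $\Pi\sum\alpha_iz_{s_i}=0$. For $\veta=\sum\alpha_i\veta_i$ we have
\[
\N(\veta)\le C\sqrt n\,\big(N^{-4}\delta_*^{-C_1}+\theta\big)\le C\delta_* .
\]
This contradicts $\frac12c_0\le Q'_{s_*}(\veta,\veta)\le C\N(\veta)^2$.
\end{proof}

\section{Hydrostatic limit}\label{S4}

Fix $s$ as in Proposition \ref{Pkey}. All functions in this section are symmetric. Given $F\in L^2L^2$, estimate \eqref{key} shows that $(L^*\varphi,\varphi(0))\mapsto\iint F\cdot\varphi$ is a bounded functional on a subspace of $L^2H^6\times H^{-4}$. Extend it by zero on the orthogonal complement. We obtain $W\in L^2H^{-6}$ and $W_{\rm in}\in H^4$, linear in $F$, with
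\[
\iint F\cdot\varphi=\iint W\cdot L^*\varphi-\int W_{\rm in}\cdot\varphi(0)\qquad\mbox{whenever }\varphi(T)=0 .
\]
By uniqueness for the linear Cauchy problem, $W=:\mathcal{R}F$ is the solution of $LW=F$, $W(0)=W_{\rm in}$. Moreover,
\begin{equation}\label{ri}
\|\mathcal{R}F\|_{L^2H^{-6}}+\|(\mathcal{R}F)(0)\|_4\le C\delta^{-K}\|F\| .
\end{equation}

The function $U^s+W$ solves the Euler system if and only if $LW=-E-\A(W)W$, where $E=(0,g_1,g_2/\delta)=O(s^\infty)$. In the space $X=C([0,T];H^3)$ we consider the equation
\begin{equation}\label{LS}
W=\theta\,\mathcal{R}\big(-E-J\A(W)JW\big),\qquad 0\le\theta\le1 .
\end{equation}
The right--hand side is continuous in $W$ and maps bounded sets to bounded sets of $C([0,T];H^4)\cap C^1([0,T];H^3)$. Hence it is compact.

Suppose that \eqref{LS} has a solution with $\|W\|_X=\delta^N$. Since $\|J\A(W)JW\|\le\delta^{-C}\|W\|_X^2$, estimate \eqref{ri} and Lemma \ref{Lhf} give
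\[
\delta^N\le\delta^{-C}\big(\|E\|_{L^2H^3}+\delta^{2N}+\delta^{3N/2}\big),
\]
with $C$ independent of $N$ and $j$. This is impossible if $N$ is large and $\delta$ is small. By the Leray--Schauder theorem, \eqref{LS} with $\theta=1$ has a solution with $\|W\|_X<\delta^N$.

These solutions are Lipschitz in time with values in $H^2$, uniformly in $j$. Letting $j\to\infty$ along a subsequence, we get a classical solution $U^s+W$ of the Euler system with positive density and $\sup_t\|W\|_3\le\delta^N$. By continuous dependence and persistence of regularity \cite{Ma,Tay}, we may replace its initial value by a nearby smooth one. This establishes the following theorem.

\begin{Theorem}[Hydrostatic limit]\label{Thy}
Let $(\vr^0,\vu^0)$ be a regular hydrostatic flow on $[0,T]\times\T^2$. Then there are $s_n\to0$, $s_n>0$, and smooth symmetric solutions of \eqref{Es} with $s=s_n$ on $[0,T]\times\T^2$ which converge to $(\vr^0,\vu^0)$ in $C([0,T];H^3(\T^2))$.
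\end{Theorem}

\section{Two--stream flows}\label{S5}

Fix a smooth, periodic, supersonic two--stream flow on $[0,T]$ with $\vr_j>0$. The characteristic speeds of \eqref{TS} are the roots $\lambda$ of
\begin{equation}\label{char}
\frac{\vr_1}{(\lambda-u_1)^2}+\frac{\vr_2}{(\lambda-u_2)^2}=\frac1{h'(\vr)}=\frac{\vr}{c^2}.
\end{equation}
At $\lambda=(u_1+u_2)/2$ the left--hand side is smaller than the right--hand side. So there are four simple real roots, all different from $u_1,u_2$. We now approximate this flow by regular hydrostatic flows, in which a thin shear layer separates two uniform streams.

\subsection{Level lines of the vorticity}
Given $\vr(t,x)>0$ and $\Psi(t,x,z)$ with $\Psi|_{z=0}=0$, define for $0\le y\le1$
\begin{equation}\label{psi}
u=\Psi_z(t,x,\vr y),\qquad \vr v=-y\,\partial_t\vr-\partial_x[\Psi(t,x,\vr y)] .
\end{equation}
The equation of continuity holds identically, and $D_t$ becomes $\mathcal{D}=\partial_t+\Psi_z\partial_x-\Psi_x\partial_z$ in the coordinate $z=\vr y$. The horizontal momentum equation and the condition $v|_{y=1}=0$ read
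\begin{equation}\label{hz}
\mathcal{D}\Psi_z+\partial_xh(\vr)=0,\qquad \partial_t\vr+\partial_x[\Psi(t,x,\vr)]=0 .
\end{equation}
The $z$--derivative of the first equation is $\mathcal{D}q=0$, where $q=\Psi_{zz}$.

Let $\kappa>0$ be small. Choose a smooth function $\Gamma$ that vanishes outside $(0,3)$, equals $1/\kappa$ on $[1,2]$, and has $\Gamma'>0$ on $(0,1)$ and $\Gamma'<0$ on $(2,3)$. Put $I_1=[0,1]$ and $I_2=[2,3]$. As in \cite{Za,Te}, we describe $q$ by its level lines $z=Z(t,x,\beta)$, $\beta\in I_1\cup I_2$, and set
\[
\Psi=u_-z+\tfrac12\int(z-Z)_+^2\,\D\Gamma .
\]
If $Z$ is smooth, increasing in $\beta$ with $Z_\beta>0$, and $0<Z<\vr$, then $\Psi$ is smooth and $q=\Gamma(\beta)$ at $z=Z(\beta)$. System \eqref{hz} is then satisfied provided $X=(u_-,\vr,Z)$ solves
\begin{equation}\label{lev}
\begin{gathered}
\partial_tu_-+\partial_x\big(\tfrac12u_-^2+h(\vr)\big)=0,\qquad
\partial_t\vr+\partial_x\Big(u_-\vr+\tfrac12\int(\vr-Z)^2\,\D\Gamma\Big)=0,\\
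\partial_tZ(\beta)+\partial_x\Big(u_-Z(\beta)+\tfrac12\int_0^\beta(Z(\beta)-Z(\beta'))^2\,\D\Gamma(\beta')\Big)=0 .
\end{gathered}
\end{equation}
We study \eqref{lev} without assuming monotonicity of $Z$. Write it as $\partial_tX+\M(X)\partial_xX=0$, and put
\[
u_+=u_--\int Z\,\D\Gamma,\qquad u(\beta)=u_-+\int_0^\beta(Z(\beta)-Z(\beta'))\,\D\Gamma(\beta').
\]
For bounded $Z$, the Jacobian $\M$ is a bounded operator on $\mathcal{H}=\R^2\times L^2(|\D\Gamma|)$. It maps $w=(\alpha,r,\zeta)$ to
\[
\Big(u_-\alpha+h'r,\quad\vr\alpha+u_+r-\int(\vr-Z)\zeta\,\D\Gamma,\quad
Z\alpha+u\zeta-\int_0^\beta(Z(\beta)-Z(\beta'))\zeta(\beta')\,\D\Gamma(\beta')\Big).
\]
It is symmetric with respect to the non--degenerate form $\mathcal{B}(w,\tilde w)=\alpha\tilde r+\tilde\alpha r+\int(r-\zeta)(\tilde r-\tilde\zeta)\,\D\Gamma$. Indeed, as $\int\D\Gamma=0$,
\begin{align*}
\mathcal{B}(\M w,\tilde w)={}&h'r\tilde r+\vr\alpha\tilde\alpha+u_+\mathcal{B}(w,\tilde w)
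+\int\big[(u-u_+)\zeta\tilde\zeta-(\vr-Z)(\alpha\tilde\zeta+\tilde\alpha\zeta)\big]\D\Gamma\\
&+\iint\big(\vr-Z(\max\{\beta,\beta'\})\big)\zeta(\beta)\tilde\zeta(\beta')\,\D\Gamma(\beta)\,\D\Gamma(\beta') .
\end{align*}

\subsection{Existence}
First let $Z=Z_j(t,x)$ on $I_j$. In the variables $\vr_1=Z_1$, $\vr_2=\vr-Z_2$, $u_1=u_-$, $u_2=u_+$, system \eqref{lev} is exactly \eqref{TS}, except that
\[
\vr=\vr_1+\vr_2+\kappa(u_2-u_1).
\]
This is a small perturbation of a strictly hyperbolic system. For small $\kappa$ it has a smooth solution $X^\sharp$ on $[0,T]$, which tends to the given two--stream flow as $\kappa\to0$. We fix such a $\kappa$.

The operator $\M(X^\sharp)$ has four simple real eigenvalues, different from $u_1,u_2$, on the subspace where $\zeta$ is constant on each $I_j$. It equals $u_j$ times the identity on the vectors $(0,0,\zeta)$ with $\zeta$ supported in $I_j$ and $\int\zeta\,\D\Gamma=0$. These six eigenspaces span $\mathcal{H}$ and are $\mathcal{B}$--orthogonal, and $\mathcal{B}$ is uniformly definite on each of them. Let $\pi(t,x;\cdot)$ be the interpolation polynomial whose value at each eigenvalue is the corresponding sign of $\mathcal{B}$. Then
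\[
\mathcal{B}\big(\pi(t,x;\M(X))\,\cdot\,,\,\cdot\,\big)
\]
is a smooth, positive definite symmetrizer of $\M(X)$ for all $X$ uniformly close to $X^\sharp$.

We solve \eqref{lev} with the data $X^\sharp(0)+\varsigma(0,0,\beta)$, where $\varsigma>0$ is small. For $m\ge4$ we estimate $Y=X-X^\sharp$ in the norm
\[
\|Y\|_{H^m_x(\mathcal{H})}+\sup_\beta\|Y(\beta)\|_{H^{m-1}_x}.
\]
The first part is estimated by means of the symmetrizer. In each commutator term one factor carries at most $m-2$ derivatives, and is therefore bounded uniformly in $(x,\beta)$. This suffices because $\|(\M'(X)w)\tilde w\|_{\mathcal{H}}\le C\|w\|_{\mathcal{H}}\|\tilde w\|_\infty$, and likewise with the roles of $w,\tilde w$ exchanged. The second part is estimated from the scalar transport equation
\[
\partial_tZ+u(\beta)\partial_xZ=-Z\partial_xu_-+\int_0^\beta(Z(\beta)-Z(\beta'))\partial_xZ(\beta')\,\D\Gamma(\beta'),
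\]
whose right--hand side is controlled in $H_x^{m-1}$, uniformly in $\beta$. The usual iteration for symmetrizable systems \cite{Ma} now gives a solution on $[0,T]$ which is smooth in $(t,x)$ and satisfies $Y=O(\varsigma)$.

The coefficients of the scalar equation for $Z(\beta)$ are $\Gamma(\beta)$ and integrals over $(0,\beta)$. They have one more derivative in $\beta$ than $Z$, so $Z$ is smooth in $\beta$ by induction. Moreover, $\partial_tZ_\beta+\partial_x(u(\beta)Z_\beta)=0$, whence $Z_\beta>0$. The inequalities $0<Z(0)$, $Z(1)<Z(2)$, $Z(3)<\vr$ follow from the smallness of $Y$.

In the resulting flow \eqref{psi}, $u=u_-$ for $z\le Z(0)$, $u=u_+$ for $z\ge Z(3)$, and $u$ is monotone in between. Near $y=0$ and $y=1$ the function $v$ is affine in $y$, and it vanishes on these lines. Reflection therefore gives a hydrostatic flow on $\T^2$.

\subsection{Regularity}
We have to solve $\LL_0(r,\vw)=(F_0,F_1,F_2)$. Take $r=(h')^{-1}\int_0^yF_2+\bar r(t,x)$, where $\bar r$ solves a transport equation chosen so that $F_0-\partial_tr-\Div(r\vu)$ has zero mean in $y$. Let $\vr w_2$ be the primitive in $y$ of the latter function, and let $w_1=0$. Subtracting this triple, we reduce the problem to $F_0=F_2=0$.

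By linearization of \eqref{psi}, it is then enough to solve the linearization of \eqref{hz} for variations $(r,\phi)$ of $(\vr,\Psi)$, with the source $F(t,x,z)=F_1(t,x,z/\vr)$ in the first equation. This amounts to
\begin{equation}\label{lin}
\begin{gathered}
\mathcal{D}\phi_{zz}+\phi_zq_x-\phi_xq_z=F_z,\qquad
\partial_t\alpha+\partial_x(u_-\alpha+h'r)=F|_{z=0},\\
\partial_tr+\partial_x\big(u_+r+\phi(t,x,\vr)\big)=0,
\end{gathered}
\end{equation}
where $\phi|_{z=0}=0$ and $\alpha=\phi_z|_{z=0}$. All initial data are taken to be zero.

Let $\phi^*$ vanish together with $\phi^*_z$ at $z=0$ and solve $\mathcal{D}\phi^*_{zz}=F_z$. Set
\[
\phi=\phi^*+\alpha z-\int(z-Z)_+\,\zeta\,\D\Gamma .
\]
Then $(\phi-\phi^*)_{zz}=-\zeta q_z$ on the level lines, and it vanishes elsewhere. Using $q_z=\Gamma'/Z_\beta$, we see that the first equation in \eqref{lin} follows from $\partial_t\zeta+\partial_x(u(\beta)\zeta+\phi(t,x,Z))=0$. Thus \eqref{lin} holds if $w=(\alpha,r,\zeta)$ solves
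\[
\partial_tw+\partial_x(\M(X)w)=\big(F|_{z=0},\,-\partial_x[\phi^*(t,x,\vr)],\,-\partial_x[\phi^*(t,x,Z)]\big).
\]
This system has a smooth solution by the estimates of the previous subsection.

It remains to check smoothness after reflection. In the invariant strips $z<Z(0)$ and $z>Z(3)$ we have $u_y=0$. There $w_1$ solves $D_tw_1+u_xw_1=F_1-\partial_x(h'r)$ with zero data, so its even extension is smooth. The odd extension of $w_2$ is smooth by the linearized equation of continuity. Hence the flow is regular.

\subsection{Convergence}
Apply Theorem \ref{Thy}, return to the physical variables, and let $\varsigma\to0$ and then $\kappa\to0$ along a diagonal sequence. We obtain smooth periodic solutions $(\vr^n,\vu^n)$ of the Euler system. The fraction of a period in $x_2$ occupied by the $j$-th stream tends to $\vr_j/\vr$.

Fix $n$. The density is positive, so in the $H^m$ energy estimate for \eqref{NS} the leading viscous term has the good sign and absorbs its own commutators, up to terms $O(\ep)$. This is the classical uniform local theory \cite{Ka}. Consequently, for small $\ep$, the solution of \eqref{NS} with the data $(\vr^n,\vu^n)(0)$ is smooth on $[0,T]$, and it tends to $(\vr^n,\vu^n)$ in $C([0,T];H^m)$ for every $m$. Finally, we let $n=n(\ep)\to\infty$ sufficiently slowly.

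From now on $\vu$ is again the physical velocity, and $\langle\cdot\rangle$ denotes the mean over a period in $x_2$. The above argument proves our main theorem.

\begin{Theorem}[Two--stream limit]\label{Tts}
Let $\gamma>1$, and let $(\vr_j,u_j)_{j=1,2}$ be a smooth, periodic, supersonic two--stream flow on $[0,T]\times\R$ with $\vr_j>0$. Then for all small $\ep>0$ there are smooth solutions $(\vr^\ep,\vu^\ep)$ of \eqref{NS} on $[0,T]\times\R^2$, with the same period in $x_1$ and with a period in $x_2$ tending to zero, such that, uniformly as $\ep\to0$,
\[
\vr^\ep\to\vr,\qquad {\rm dist}\big(\vu^\ep,[u_1,u_2]\times\{0\}\big)\to0,\qquad \ep\,\mathbb{S}(\nabla\vu^\ep):\nabla\vu^\ep\to0,
\]
\[
\langle b(\vu^\ep)\rangle\to\frac{\vr_1}{\vr}\,b(u_1,0)+\frac{\vr_2}{\vr}\,b(u_2,0)\qquad\mbox{for every }b\in C(\R^2).
\]
There is also a sequence of smooth solutions of the Euler system with the same limit.
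\end{Theorem}

\section{Reynolds defect from strongly convergent data}\label{S6}

\subsection{Smooth data}
Let $\gamma=2$ and $\sigma_j=\sqrt{8a\vr_j}$. System \eqref{TS} becomes
\begin{equation}\label{sig}
\partial_t\sigma_j+u_j\partial_x\sigma_j+\tfrac12\sigma_j\partial_xu_j=0,\qquad
\partial_tu_j+u_j\partial_xu_j+\tfrac12(\sigma_1\partial_x\sigma_1+\sigma_2\partial_x\sigma_2)=0 .
\end{equation}

\begin{Lemma}\label{Lsym}
System \eqref{sig} is smoothly symmetrizable near the state $\sigma_1=\sigma_2=0$, $u_1=-1$, $u_2=1$.
\end{Lemma}

\begin{proof}
At this state the matrix of the system is diagonal, with the double eigenvalues $-1$ and $1$. Nearby, it is therefore smoothly conjugate to a block--diagonal matrix with $2\times2$ blocks $M_1,M_2$. If $\sigma_j=0$, the coordinate directions $\sigma_j$ and $u_j$ are both eigenvectors with eigenvalue $u_j$. Hence $M_j=u_j\mathbb{I}+\sigma_jN_j$ with $N_j$ smooth. By first order perturbation theory, $N_j$ at the reference state is similar to the derivative in $\sigma_j$ of the $j$-th diagonal block of \eqref{sig}. Its eigenvalues are $\pm\frac12$. So $N_j$, and with it $M_j$, is smoothly diagonalizable over $\R$.
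\end{proof}

Let $\sigma_1^0,\sigma_2^0\ge0$ be smooth, non--zero, and supported in $(0,1)$ and $(-1,0)$, respectively. Extend them with period $6$. We solve \eqref{sig} with the data
\[
\sigma_j=\sigma_j^0+\eta,\qquad u_1=-V,\qquad u_2=V,\qquad 0\le\eta\le1 .
\]
Dividing all unknowns by $V$ and using $Vt$ as time, we get a small perturbation of the state in Lemma \ref{Lsym}. For large $V$, the solution thus exists up to $T=2/V$. It is smooth and supersonic, it depends continuously on $\eta$, and each $u_j$ stays within $V/4$ of its initial value.

For $\eta>0$ both densities are positive, and Theorem \ref{Tts} applies. For $\eta=0$ the support of $\vr_j$ is transported by $u_j$. The two supports stay in $(-\frac52,\frac52)$ modulo the period. They are disjoint near $t=0$ and near $t=T$, but in the opposite order. Two trajectories carrying positive densities must therefore cross, and $\mathfrak{R}>0$ at the crossing point. As $\mathfrak{R}$ is continuous and vanishes at $x=3$, we have $\partial_x\mathfrak{R}\not\equiv0$. A diagonal argument with $\eta\to0$ gives the next result.

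\begin{Theorem}[Colliding clouds]\label{Tcl}
Let $\gamma=2$, let $\vr_{\rm in}=((\sigma_1^0)^2+(\sigma_2^0)^2)/(8a)$, and let $V$ be large enough. Let $u_{\rm in}$ be a smooth periodic function equal to $-V$ on the support of $\sigma_1^0$ and to $V$ on the support of $\sigma_2^0$. Then there are smooth, uniformly bounded solutions of \eqref{NS} on $[0,2/V]\times\R^2$, with $\vr^\ep>0$, of period $6$ in $x_1$ and periodic in $x_2$, such that as $\ep\to0$:
\begin{itemize}
\item The data converge strongly to the $C^\infty$ datum $(\vr_{\rm in},(u_{\rm in},0))$. Namely, $\vr^\ep(0)\to\vr_{\rm in}$ and $\langle\vr^\ep|\vu^\ep-(u_{\rm in},0)|^2\rangle(0)\to0$ uniformly.
\item We have $\vr^\ep\to\vr$ uniformly and $\vr^\ep\vu^\ep\to(m,0)$ weakly-$(*)$ at every time. The rate of energy dissipation tends to zero uniformly.
\item The limit $(\vr,m)$ is smooth and satisfies \eqref{Rey} with $\partial_x\mathfrak{R}\not\equiv0$. In particular, it is not a weak solution of the Euler system.
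\item Near $t=0$ and near $t=2/V$ the convergence is strong and $\mathfrak{R}=0$. In between, the two clouds pass through each other.
\end{itemize}
\end{Theorem}

\subsection{Riemann data}
Let $\gamma>1$. Consider the data $(\vr_L,u_L)$ for $x_1<0$ and $(\vr_R,u_R)$ for $x_1>0$, with positive densities and no tangential velocity. Put
\[
\vr_*=\max\{\vr_L,\vr_R\},\qquad c_*=c(\vr_*),\qquad V=u_L-u_R>0,
\]
and suppose that $\epsilon=c_*/V$ is small. The constants in this subsection depend only on $\gamma$. We work in the region $\vr_j\le4\vr_*$, $u_2-u_1\ge V/2$, where flows are supersonic.

One root of \eqref{char} is
\[
\lambda=u_1+w,\qquad w=\sqrt{\vr_1G},\qquad G=\frac{h'(\vr)}{1-\theta},\qquad\theta=\frac{h'(\vr)\vr_2}{(\lambda-u_2)^2}=O(\epsilon^2).
\]
With $r=\vr_1$ as parameter, the corresponding simple wave curve is given by
\[
\frac{\D u_1}{\D r}=\frac wr,\qquad\frac{\D u_2}{\D r}=\frac{G}{\lambda-u_2},\qquad
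\frac{\D\log\vr_2}{\D r}=\frac{G}{(\lambda-u_2)^2},\qquad\mbox{and then}\quad\frac{\D h}{\D r}=G .
\]
In the parameter $\sqrt r$ this system is smooth up to $r=0$. We have $h'(\vr)\le C\max\{h'(r),h'(\vr_*)\}$ and $h\le Cc_*^2$. Therefore, as $r$ decreases to $0$, the changes of $u_1$, $u_2$, and $\log\vr_2$ are $O(c_*)$, $O(\epsilon c_*)$, and $O(\epsilon^2)$, respectively. Differentiating along the curve, we find
\[
r\frac{\D\lambda}{\D r}=w\Big(\frac32+\frac{r}{2G}\frac{\D G}{\D r}\Big)
=w\Big(\frac32+\frac{\gamma-2}{2}\,\frac r\vr\Big)+O(\epsilon^2)\Big(w+\Big|r\frac{\D\lambda}{\D r}\Big|\Big).
\]
Since $\gamma>1$, it follows that $r\,\D\lambda/\D r\ge w/2$. The curve thus defines a centered rarefaction wave with $\vr_1=0$ on its left. Reflecting $x$ and exchanging the streams, we get a second rarefaction wave, with $\vr_2=0$ on its right.

We start both curves from a middle state in the box
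\[
|\log(\vr_1/\vr_R)|\le1,\qquad|\log(\vr_2/\vr_L)|\le1,\qquad|u_1-u_R|\le c_*,\qquad|u_2-u_L|\le c_* .
\]
The end value of $(\log\vr_2,u_2/c_*)$ on the first curve differs from its initial value by $O(\epsilon)$. The same is true of $(\log\vr_1,u_1/c_*)$ on the second curve. By Brouwer's theorem, there is a middle state for which the first curve ends at $(\vr_2,u_2)=(\vr_L,u_L)$ and the second at $(\vr_1,u_1)=(\vr_R,u_R)$. The speeds of the two waves are $u_R+O(c_*)$ and $u_L+O(c_*)$, so the waves are correctly ordered. We have found a self--similar two--stream flow, continuous for $t>0$, whose total density and momentum attain the Riemann data. Its defect $\mathfrak{R}$ is compactly supported in $x/t$ and positive in the middle state.

To apply Theorem \ref{Tts}, we stop each curve where the vanishing density equals $\eta>0$, and parametrize it by $\lambda$. Any smooth solution of $\partial_t\lambda+\lambda\partial_x\lambda=0$ with values in the range of the parameter gives a smooth simple wave. For our two waves we choose non--decreasing data for $\lambda$, which vary only in $(-\eta,0)$ and in $(0,\eta)$, respectively. Far to the right, we return along the two curves to the left state. We do so by means of two further simple waves, with decreasing $\lambda$ of slope less than $\eta/2$ in modulus. We repeat this pattern periodically.

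If the spacings are large enough, the waves neither break nor meet for $t\le1/\eta$. The resulting smooth flows tend to the self--similar one as $\eta\to0$, locally uniformly away from the origin of the $(t,x)$--plane. Taking a diagonal family, we conclude as follows.

\begin{Theorem}[Riemann data]\label{Tri}
For every $\gamma>1$ there is $M_\gamma$ with the following property. If $u_L-u_R\ge M_\gamma\max\{c(\vr_L),c(\vr_R)\}$, there are smooth periodic solutions of \eqref{NS} on $[0,T_\ep]\times\R^2$, $T_\ep\to\infty$, uniformly bounded and uniformly separated from vacuum, such that as $\ep\to0$:
\begin{itemize}
\item The data converge to the Riemann data in $L^q_{\rm loc}(\R^2)$ for all $q<\infty$, and the rate of energy dissipation tends to zero uniformly.
\item We have $\vr^\ep\to\vr$ locally uniformly for $t>0$, and $\vr^\ep\vu^\ep\to(m,0)$ weakly-$(*)$ on compact sets.
\item The limit $(\vr,m)$ is a continuous function of $x_1/t$ and satisfies \eqref{Rey} with $\partial_x\mathfrak{R}\not\equiv0$.
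\end{itemize}
The same limit is attained by smooth solutions of the Euler system.
\end{Theorem}

For a single shock, $(u_L-u_R)^2=(p(\vr_L)-p(\vr_R))(\vr_R^{-1}-\vr_L^{-1})$. Hence the theorem covers every admissible shock with a sufficiently large density ratio.

\subsection{Statistical limit}
We compare these limits with those of planar viscous flows, for two kinds of data.

(a) Let the datum be a single admissible shock covered by Theorem \ref{Tri}. The viscous shock profiles \cite{Gi} solve \eqref{NS} and converge to the shock.

(b) Let $\gamma=2$, and let the clouds be infinite. Specifically, $\sigma_2^0\ge0$ is smooth and supported in $(-\infty,0)$, it is a positive constant near $-\infty$, and it is non--zero on $(-1,0)$. Moreover, $\sigma_1^0(x)=\sigma_2^0(-x)$. We define $\vr_{\rm in}$ and $u_{\rm in}$ as in Theorem \ref{Tcl}, without periodicity.

Cut the clouds off at a large distance with a fixed profile, and extend them periodically. By the finite speed of propagation for \eqref{sig}, neither the admissible range of $V$ nor, on compact sets, the solution depends on that distance. The proof of Theorem \ref{Tcl} then gives solutions of \eqref{NS} whose data converge locally in energy to the smooth datum. Their limit has a compactly supported defect $\mathfrak{R}\not\equiv0$.

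On the other hand, Chen and Perepelitsa \cite{CP} consider planar smooth data with positive density and fixed end states of positive density. They assume that the data converge in distributions, and that the relative energy, the relative momentum in $L^1$, and $\ep^2\int|\partial_x\vr|^2\vr^{-3}$ are uniformly bounded. They prove that a subsequence of the solutions of \eqref{NS} converges almost everywhere to a finite energy entropy solution of the Euler system. This applies to the data $(\vr_{\rm in}+\sqrt\ep\chi,u_{\rm in})$, where $0\le\chi\in C_c^\infty(\R)$ equals $1$ near the vacuum set.

In either case we have two sequences with the same viscosities $\ep_n\to0$ and the same limit datum. One tends to a weak solution $\mathcal{U}_{\rm E}$ of the Euler system, the other to a two--stream limit $\mathcal{U}_{\rm TS}$. Given $\theta\in(0,1]$, we interlace them so that the second one has asymptotic frequency $\theta$. The Ces\`aro averages of the Dirac masses at $(\vr^n,\vr^n\vu^n)$ then converge narrowly, on the space of distributions, to
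\begin{equation}\label{law}
\mathcal{V}=(1-\theta)\,\delta_{\mathcal{U}_{\rm E}}+\theta\,\delta_{\mathcal{U}_{\rm TS}} .
\end{equation}

In \cite{FH}, two laws are called \emph{statistically equivalent} if they give the same local expectations of $\vr$, $\mathbf{m}=\vr\vu$, $p(\vr)$, $|\mathbf{m}|^2/\vr$, and $(|x-x_0|^2|\mathbf{m}|^2-|\mathbf{m}\cdot(x-x_0)|^2)/\vr$ for all $x_0$. The terms quadratic in $x_0$ show that the expectations of $\mathbf{m}\otimes\mathbf{m}/\vr$ agree as well. An It\^o integral has mean zero. So if $\mathcal{V}$ were equivalent to a solution of the Euler system driven by a square integrable It\^o noise, the expectation of \eqref{Rey} would give $\theta\,\partial_x\mathfrak{R}=0$. This is false.

\begin{Corollary}[No selection by viscosity]\label{Cst}
For the shocks in {\rm (a)} and the $C^\infty$ data in {\rm (b)}, the vanishing viscosity limit is not unique in the class of smooth solutions of \eqref{NS} whose initial densities and momenta converge in $L^q_{\rm loc}(\R^2)$ for all $q<\infty$. Each of the laws \eqref{law} is a statistical limit of such solutions. None of them is statistically equivalent to a solution of the Euler system, deterministic or driven by a square integrable It\^o noise.
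\end{Corollary}

\section{Concluding remarks}\label{S7}

We have seen that the oscillatory scenario described in \cite{FH} occurs without forcing and without any boundary. It can start from a smooth flow, and it can end in a smooth flow again. Corollary \ref{Cst} shows that it may also be mixed, in any proportion, with convergence to a solution of the Euler system.

The results have the following limitations.
\begin{itemize}
\item {\bf Initial data.} The data depend on $\ep$ and do not converge uniformly. Their velocity differs from the limit by an amount of order $V$ on filaments of vanishing mass fraction. In Theorem \ref{Tri} and Corollary \ref{Cst} the convergence is only local. We make no claim about data independent of $\ep$.
\item {\bf Order of the limits.} The viscosity is chosen after the thickness of the layers. The initial corrections that suppress the instabilities are not explicit.
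\item {\bf Range of parameters.} The smooth data contain vacuum, and for them we need $\gamma=2$ in Lemma \ref{Lsym}. The Riemann data must have a large jump. We do not know whether weak shocks, or smooth data without vacuum, admit inviscid limits of this kind.
\end{itemize}

\end{document}
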